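\documentclass[preprint]{elsarticle}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\DeclareMathOperator{\sech}{sech}
\newcommand{\ka}{\kappa}
\newcommand{\prt}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}

\begin{document}

\title{Long-time dynamics and energy loss of ring and spherical dark solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The energy conservation law for ring and spherical dark solitons is derived rigorously from the
radial Gross-Pitaevskii equation, and the time scale on which it fails is found. A ring of large
initial radius $R_0$ is shown to persist up to times $\exp(cR_0)$, and a sphere up to times
$cR_0^2$. At these times a finite fraction of the soliton energy has been converted into sound.
The quantity $R(1-V^2)^{3/2}$ of a ring decreases by $\frac16\ln(R/R_0)$, and the quantity
$R^2(1-V^2)^{3/2}$ of a sphere by $\frac23t$. Both laws are proved with error bounds.
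\end{abstract}

\maketitle

\section{Introduction}

Radially symmetric waves in a uniform repulsive condensate, or in a defocusing Kerr medium, obey
the Gross-Pitaevskii (GP) equation
\begin{equation}\label{gp}
 i\psi_t+\tfrac12\Big(\psi_{rr}+\frac{\nu}{r}\psi_r\Big)=\eta\psi,\qquad \eta=|\psi|^2-1,
\end{equation}
where $\nu=1$ in the plane and $\nu=2$ in space. It conserves the energy
\[
 E=\int_0^\infty h\,r^\nu dr,\qquad h=\tfrac12|\psi_r|^2+\tfrac12\eta^2 .
\]
For $\nu=0$ there is a dark soliton $\ka\tanh[\ka(r-Vt)]+iV$, where $\ka=\sqrt{1-V^2}$, with energy
$\frac43\ka^3$. Kamchatnov and Korneev \cite{kk10}, extending the approach of Ref.~\cite{kp04},
treated a curved soliton of radius $R$ as a particle with constant energy. For Eq.~(\ref{gp}) this gives
\begin{equation}\label{law}
 R^\nu(1-\dot R^2)^{3/2}=\mathrm{const},\qquad \ddot R=\frac{\nu(1-\dot R^2)}{3R},
\end{equation}
in agreement with the perturbation theory of Kivshar and Yang \cite{ky94}. The method was later
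extended to bent filaments and shells \cite{kwcf17} and to rings on a flowing background \cite{kst25}.

These derivations are formal and neglect the energy carried off by sound. Accelerated dark solitons
are known to radiate \cite{pfk05,anhf}. So do solitons of the cylindrical and spherical
Korteweg-de Vries (KdV) equations, whose shelves were studied by asymptotic methods and exact
solutions \cite{kk79,cd78,j99,hrs23}. The cylindrical KdV approximation was justified for a
Boussinesq equation in Ref.~\cite{hps25}. The closest rigorous result on dark solitons known to us
is due to Holmer and Malik \cite{hm26}. It treats a straight soliton in an external momentum field of
length scale $\ell$, up to times of order $\ell\ln\ell$, as long as the soliton is neither black nor
shallow. A contracting ring, however, becomes black at its turning point, and every ring becomes
shallow as it expands.

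In this Letter we prove Eq.~(\ref{law}) on the whole range of times where it is valid and find the
law of its violation. We take smooth radial initial data
\begin{equation}\label{data}
 \psi(r,0)=\ka_0\tanh[\ka_0(r-R_0)]+iV_0+\varphi(r),\qquad \ka_0=\sqrt{1-V_0^2},
\end{equation}
with $\|\varphi\|_{H^1(\mathbb R^{\nu+1})}\le1$ and $\varphi=0$ for $r\ge2R_0$. The solution is global,
and its difference from the constant value at infinity stays in all Sobolev spaces \cite{bs99,g06}.
Put $T=R_0+t$ and
\[
\begin{array}{llll}
 \nu=1:&\Phi=\ln(T/R_0),&\Phi_1=\ln^2R_0,&\Lambda=\min\{(1+\Phi)^2,\ \Phi_1+\Phi\},\\
 \nu=2:&\Phi=t,&\Phi_1=R_0^{3/2},&\Lambda=T.
\end{array}
\]
For functions $R(t)$ and $V(t)$ we write
\[
 y=\ka(r-R),\qquad N=R^\nu\ka^3,\qquad N_0=N(0),\qquad L=(N_0/T^{\nu-1})^{1/2}.
\]

\begin{theorem}
Let $|V_0|<1$. There are $c,C>0$, depending only on $V_0$, such that the following holds for all
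large $R_0$. On the interval $0\le\Phi\le cR_0^\nu$ there exist $C^1$ functions $R(t)$, $V(t)$ with
$|R(0)-R_0|+|V(0)-V_0|\le CR_0^{-\nu/2}$, $T/C\le R\le2T$, and these properties.

{\rm(i)} The soliton keeps its form and its energy:
\begin{gather*}
 \int_0^\infty\big[(\eta+\ka^2\sech^2y)^2+(|\psi_r|-\ka^2\sech^2y)^2\big]r^\nu dr\le C\Lambda,\\
 |N-N_0|\le C\Lambda,\qquad |\dot R-V|\le C\ka^2(\Lambda/N_0)^{1/2}.
\end{gather*}

{\rm(ii)} For fixed $K$ and $t\le KR_0$, the radius differs by at most a constant $C_K$ from the
solution of the Newton equation in {\rm(\ref{law})} with the data $R(0)$, $V(0)$.

{\rm(iii)} For $\Phi\ge\Phi_1$,
\begin{equation}\label{main}
 \Big|N-N_0+\frac{\nu^2}{6}\Phi\Big|\le
 C\Phi\Big[\Big(\frac{\Phi_1}{\Phi}\Big)^{1/2}+\Big(\frac{\Phi}{N_0}\Big)^{1/4}\Big].
\end{equation}
Moreover, the mean value of $\big|\int_{|y|\le L}h\,r^\nu dr-\frac43N\big|$ over $[t/2,t]$ is at most
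$C\Phi/L$.
\end{theorem}

The bounds in (i) should be compared with $N_0\approx\ka_0^3R_0^\nu$. Thus the conservation law
is asymptotically exact as long as $\Phi\ll R_0^\nu$, that is, for $\ln t\ll R_0$ in the plane and
for $t\ll R_0^2$ in space. These scales are sharp, since by (iii), with $c$ taken small, a fixed
fraction of the energy has left the soliton at $\Phi=cR_0^\nu$.

In Section 2 we remove the soliton by a transformation of Miura type, an idea used in stability
theory by Merle and Vega \cite{mv03}. In Section 3 we derive the equations of motion and bound their
errors by a local virial estimate in the spirit of Refs.~\cite{mm05,h11}. In Section 4 we calculate
the energy loss with the help of an inequality of Morawetz type \cite{m68}.

\section{Separation of a soliton from its radiation}

\subsection{Change of variables}

Given $V(t)$, we write
\begin{equation}\label{miura}
 \psi=e^{i\theta}(a+ib),\qquad v\equiv\theta_r=2(V-b),\qquad \xi=\eta+a_r,
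\end{equation}
with real $\theta,a,b$. The middle relation is a first order differential equation for $\theta$.
If $n_r=-2an$, it says that $\Psi=\sqrt n\,e^{i\theta/2}$ solves the Zakharov-Shabat problem
$\Psi_r=iV\Psi-\psi\bar\Psi$ \cite{zs73}. A straight soliton, including the black one, corresponds to
$\xi=v=0$. Direct substitution gives
\begin{gather}
 e^{-i\theta}\psi_r=P+iQ,\qquad P=a_r-bv,\qquad Q=av-\tfrac12v_r,\label{PQ}\\
 a_r+a^2-\ka^2=A\equiv\xi+Vv-\tfrac14v^2,\label{ric}\\
 j\equiv\mathrm{Im}(\bar\psi\psi_r)=(1+\xi)v-\big((V+\tfrac12v)a\big)_r,\label{cur}
\end{gather}
and $h=h_*+\Pi_r$, where
\begin{equation}\label{en}
 h_*=\tfrac12\big[\xi^2+(1+\xi)v^2+\tfrac14v_r^2\big],\qquad \Pi=\ka^2a-\tfrac13a^3-\tfrac14av^2.
\end{equation}
Put $\sigma=\nu/(2r)$, $Z=\theta_t+\xi+\frac12v^2$ and $Y=bZ-\sigma Q$. The imaginary and real parts of
$e^{-i\theta}\psi_t$, calculated from Eq.~(\ref{gp}), yield
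\begin{equation}\label{Za}
 Z_r-2aZ=2(\dot V-\sigma P),\qquad a_t=-Va_r-\tfrac12Q_r+Y.
\end{equation}
Together with the continuity equation $\eta_t+j_r+2\sigma j=0$ this gives
\begin{equation}\label{kb}
 \xi_t+\big((1+\xi)v-\tfrac14v_{rr}\big)_r=Y_r-2\sigma j,\qquad v_t+\big(\xi+\tfrac12v^2\big)_r=Z_r.
\end{equation}
The left-hand sides form the Kaup-Boussinesq system \cite{k75}. The soliton does not appear in them,
and for this reason our estimates will be uniform in its depth.

\subsection{Definition of the radius and the velocity}

We use Eq.~(\ref{miura}) for $r\ge r_1=\alpha T$, where $\alpha>0$ depends only on $V_0$ and is chosen
in Section 3.1. Let
\[
 q=Va+\ka b,\qquad p=Vb-\ka a,
\]
so that $(q,p)\to(0,1)$ on the inner side of a straight soliton. We determine $\theta$ and $V$ by
requiring that $\theta$ be bounded and that
\begin{equation}\label{bc}
 \int\varpi(r-r_1)\,q\,dr=0,
\end{equation}
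where $\varpi\ge0$ is a fixed smooth function with support in $(0,1)$ and unit integral. We normalize
$n$ by $\int_{r_1}^\infty n\,dr=1$, write $\av f=\int_{r_1}^\infty nf\,dr$, and define $R=\av r$.
The radiation $U=(\xi,v,v_r)$ is measured globally and locally by
\[
 D=\int_0^{2r_1}\!h\,r^\nu dr+\int_{r_1}^\infty\!|U|^2r^\nu dr,\qquad
 W(r)^2=\ka\int_{r_1}^\infty\! e^{-\ka|r-r'|/2}|U(r')|^2dr'.
\]
We also put $W_s=W(R+sL/\ka)$ for $|s|\le2$. Note that $W(r)\le e^{\ka|r-r'|/4}W(r')$.

The proof is a continuity argument. We fix a small $\delta$, consider only times with
$L^2\ge1/\delta$, and assume that on $[0,t]$ the decomposition exists and satisfies
\begin{equation}\label{H}
 4r_1\le R\le2T,\qquad D+|N-N_0|\le\delta N_0,\qquad |a-\ka\tanh y|\le\ka/10.
\end{equation}
We shall recover these inequalities in strict form. Constants implied by $\ls$, $\asymp$ and $O$ do
not depend on $\delta$, $R_0$ or $t$. We choose first $\alpha$, then $\delta$, then $c$, and then take
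$R_0$ large. From (\ref{H}) and the Sobolev inequality on unit intervals,
\begin{equation}\label{small}
 R\ka^3\asymp L^2,\quad \int|U|^2dr\ls\frac{D}{R^\nu}\ls\delta\ka^3,\quad
 W^2\ls\frac{\ka^4D}{N_0},\quad v^2\ls\frac{W^2}{\ka}.
\end{equation}
If $r'$ lies between $R$ and $r$, then
\begin{equation}\label{ker}
 n(r)/n(r')\ls e^{-3\ka|r-r'|/2},\qquad n(R)\asymp\ka.
\end{equation}
Since $\ka R\gtrsim R^{2/3}$, the weight $n$ is smaller than every inverse power of $R$ for
$r\le3r_1$. Terms of this size, such as boundary terms at $r_1$ in averages, affect none of the
estimates and are omitted.

Let us check that the decomposition exists and can be continued. Linearization of
Eqs.~(\ref{miura}) and (\ref{bc}) in $(\theta,V)\in C_b^1\times\mathbb R$ gives
\[
 \prt_r\theta_1-2a\theta_1-2V_1=f,\qquad \int\varpi\,p\,(\theta_1-V_1/\ka)\,dr=f_0 .
\]
The solution is bounded exactly when $n(r_1)\theta_1(r_1)+2V_1+\av f=0$. As $n(r_1)$ is negligible and
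$p\asymp1$ near $r_1$, these relations determine $V_1$ and $\theta_1(r_1)$. By (\ref{ker}) the inverse
operator is bounded, uniformly in $R_0$ when $\ka\asymp1$.

At $t=0$ we have $|\varphi|\ls R_0^{-\nu/2}$ for $r\ge r_1$. The implicit function theorem gives a
solution with $\|\theta\|_{C^1}$, $|V-V_0|$, and hence $|R-R_0|$, of order $R_0^{-\nu/2}$. The relations
\[
 v_r-2av=-2Q,\qquad \xi=(\eta+P)+bv,
\]
in which $Q$ and $\eta+P$ vanish for the unperturbed profile, give $D(0)\ls1$. They also show that
$D$ is continuous in $t$. The same theorem continues $(\theta,V)$ as $C^1$ functions of $t$. The bounds
on $\dot V$ and $Z$ in Section 3.1 show that $(\theta,V)$ has a limit at the end of any finite interval
on which (\ref{H}) holds.

\subsection{Form and energy of the soliton}

Put $a_0=\ka\tanh y$, $n_0=\frac12\ka\sech^2y$ and $\tilde a=a-a_0$. Equation (\ref{ric}) reads
$\tilde a_r+(a+a_0)\tilde a=A$. Integrating it away from $R$ we get
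\[
 \tilde a(r)=\tilde a(R)\,e^{-\int_R^r(a+a_0)}+O(W(r)/\ka).
\]
Hence $H=\int_R^r\tilde a=\tilde a(R)H_1+O(\ka^{-2}W_0e^{|y|/4})$, where $H_1$ has the sign of $y$ and
$|H_1|\asymp\min(|y|,1)/\ka$. Now $n$ is proportional to $n_0e^{-2H}$, and
$e^{-2H}-1=-2He^{\vartheta}$ with $|\vartheta|\le|y|/5$. The condition $\av y=0$ becomes
$\int y\,n_0e^\vartheta H\,dr=0$, which forces $|\tilde a(R)|\ls W_0/\ka$. Therefore
\begin{equation}\label{shape}
 |\tilde a|\ls W/\ka\ls\delta^{1/2}\ka,\qquad |n-n_0|\ls\ka^{-1}W_0e^{-|y|},
\end{equation}
which improves the last inequality in (\ref{H}). By Eqs.~(\ref{miura})--(\ref{cur}),
\begin{equation}\label{point}
\begin{gathered}
 a_r,\ P,\ -\eta=\ka^2\sech^2y+O(|U|+W),\\
 j=-V\ka^2\sech^2y+O(|U|+W),\qquad Q=O(|U|).
\end{gathered}
\end{equation}
So the integral in part (i) of the theorem is $O(D)$.

The function $\tilde\Pi=\Pi-\ka^2a_0+\frac13a_0^3$ obeys $|\tilde\Pi|\ls\ka e^{-2|y|}W+W^2/\ka$.
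Integration by parts over any interval in $r\ge r_1$ gives
\begin{equation}\label{en2}
 \int(h-h_*)r^\nu dr=\int\ka^4\sech^4y\;r^\nu dr+\big[r^\nu\tilde\Pi\big]
 +O\Big(\ka^2R^{\nu-1}+\frac{D}{\ka R}\Big).
\end{equation}
By the mean value theorem there is $r_*\in[2r_1,3r_1]$ at which $r^\nu|\tilde\Pi|\ls D/(\ka R)$. Then
\begin{equation}\label{en3}
 E=\tfrac43N+\int_0^{r_*}h\,r^\nu dr+\int_{r_*}^\infty h_*r^\nu dr+O\Big(R^{\nu-1}+\frac D{\ka R}\Big).
\end{equation}

The sum of the two integrals is comparable with $D$. Since $h_*\asymp|U|^2$ and (\ref{point}) holds,
we only have to show that $\int_{r_1}^{r_*}|U|^2dr\ls\int_{r_1}^{r_*}h\,dr$. On this interval
$q=O(\delta^{1/2}\ka)$ and $p=1+O(\delta^{1/2})$. The identities
\[
 q_r=VP+\ka Q+pv,\qquad v=2V(1-p)-2\ka q,\qquad 1-p=\frac{q^2-\eta}{1+p}
\]
give $q_r+(2+O(\delta^{1/2}))\ka q=O(\sqrt h)$. By (\ref{bc}), $q$ vanishes somewhere in
$[r_1,r_1+1]$, so $\int\ka^2q^2\ls\int h$. The same bound follows in turn for $v$, for $v_r=2(av-Q)$ and
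for $\xi=\eta+P+bv$. Comparing (\ref{en3}) at the times $0$ and $t$, we obtain $E\asymp N_0$ and
\begin{equation}\label{D}
 D\ls|N-N_0|+T^{\nu-1}.
\end{equation}

\section{Dynamics of solitons of arbitrary depth}

\subsection{Equations of motion}

We differentiate (\ref{bc}) in time, using
$q_t=p(\theta_t-\dot V/\ka)+\mathrm{Re}[(V-i\ka)e^{-i\theta}\psi_t]$. After one integration by parts
the term with $\psi_t$ is $O(1)$. Thus $\int\varpi pZ\,dr$, and by (\ref{Za}) also $Z(r_1)$, is
$O(1+|\dot V|/\ka)$. We may therefore average the first equation (\ref{Za}) with a negligible boundary
term, which gives $\dot V=\av{\sigma P}$. Since $\av{a_r}=2\av{a^2}$, Eq.~(\ref{ric}) implies
$\frac32\av{a_r}=\ka^2+\av A$, and
\begin{equation}\label{V}
 \dot V=\frac{\nu}{6R}\big(2\ka^2+\av{2\xi-Vv+v^2}\big)+O(\ka/R^2).
\end{equation}
In particular
\[
 \gamma\equiv\frac{\dot V}{\ka^2}=\frac{\nu}{3R}\Big[1+O\Big(\frac{W_0}{\ka^2}+\frac1{\ka R}\Big)\Big],
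 \qquad \frac{\dot\ka}{\ka}=O\Big(\frac1R\Big).
\]
Put $\mathcal E=|U|+W+\ka R^{-1}e^{-|y|}$. The function $\tilde Z=Z+\gamma a$ satisfies
\[
 \tilde Z_r-2a\tilde Z=(3\gamma-2\sigma)a_r+2\sigma bv-2\gamma A=O(\mathcal E/R).
\]
We integrate this equation towards $R$ from both sides and use (\ref{ker}). For $r\ge2r_1$ the result is
$|\tilde Z_r|\ls\mathcal E/R$ and $|Z|\ls\ka/R$. For $r<2r_1$ there is an additional bounded term, which
will always be multiplied by a negligible weight. With (\ref{point}), Eqs.~(\ref{kb}) become
\begin{equation}\label{kb2}
\begin{split}
 \xi_t+\big((1+\xi)v-\tfrac14v_{rr}-\tfrac12\sigma v_r\big)_r
 &=\frac{2\nu V}{3R}\ka^2\sech^2y+O(\mathcal E/R),\\
 v_t+\big(\xi+\tfrac12v^2\big)_r&=-\frac{\nu}{3R}\ka^2\sech^2y+O(\mathcal E/R).
\end{split}
\end{equation}

The second equation (\ref{Za}) gives
\[
 n_t+\big((V+\tfrac12v)n\big)_r=n\Big(\lambda(t)-2\int_R^rY\,dr'\Big)
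\]
with some function $\lambda(t)$. We multiply by $r-R$, integrate, and use $|Y|\ls(\ka+|U|)/R$ to find
\begin{equation}\label{R}
 \dot R=V+\tfrac12\av v+O\big(1/(\ka R)\big).
\end{equation}
In the derivative of $N=R^\nu\ka^3$ the leading terms of (\ref{V}) and (\ref{R}) cancel:
\begin{equation}\label{N}
 \dot N=\nu R^{\nu-1}\ka\,\av{\tfrac12v-V\xi-\tfrac12Vv^2}+O(\ka^2R^{\nu-2}).
\end{equation}

Now we can choose $\alpha$. For small $\delta$ we have $|\dot R-V|\le\frac16$, so $R\le\frac32T$ and
$\frac{d}{dt}\,\mathrm{artanh}\,V=\gamma\ge1/(6T)$. Hence $V\ge\frac12$ and $\dot R\ge\frac13$ once $T/R_0$
exceeds a constant determined by $V_0$. At all times $R^\nu\ge N\ge N_0/2$. It follows that $R\ge c_0T$,
where $c_0$ depends only on $V_0$. The choice $\alpha=c_0/8$ makes the first condition in (\ref{H}) strict.

\subsection{Passage of sound through the soliton}

The soliton is subsonic, so radiation cannot stay near it. To express this, fix $|s|\le2$ and put
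\[
 \zeta=\int_{-\infty}^{y-sL}\sech\frac{y'}2\,dy',\qquad I=R^\nu\int\zeta\xi v\,dr,
\]
\[
 \Omega_s^2=\ka^2W_s^2+\int\zeta_r(\xi-Vv)^2dr.
\]
We cut $\zeta$ off in $2r_1\le r\le3r_1$, where it is negligible. The homogeneous system (\ref{kb})
conserves $\xi v$ with the flux
$\frac12(\xi^2+v^2)+\xi v^2+\frac38v_r^2-\frac18(v^2)_{rr}$. Also
$\zeta_t=-(V+O(\delta^{1/2}\ka^2))\zeta_r+O(1/R)$. Equations (\ref{kb2}) therefore give
\begin{multline*}
 \dot I=R^\nu\int\Big\{\zeta_r\Big[\tfrac12(\xi-Vv)^2+\tfrac12\ka^2v^2+\tfrac38v_r^2+\xi v^2
 +O(\delta^{1/2}\ka^2)\xi v\Big]-\tfrac18\zeta_{rrr}v^2\Big\}dr\\
 +O\big(D/R+R^{\nu-1}\ka W_0\big).
\end{multline*}
Here $|\zeta_{rrr}|\le\frac14\ka^2\zeta_r$. For the cubic term we use (\ref{small}) and
$\ka\|f\|_\infty^2\le\ka^2\|f\|_2^2+\|f_r\|_2^2$:
\begin{equation}\label{cubic}
 \int\zeta_r|\xi|v^2dr\le\|\xi\|_2\,\|\zeta_r^{1/2}v\|_2\,\|\zeta_r^{1/2}v\|_\infty
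 \ls\delta^{1/2}\int\zeta_r(\ka^2v^2+v_r^2)dr.
\end{equation}
Consequently $\dot I\ge c_1R^\nu\Omega_s^2-C(D/R+R^{\nu-1}\Omega_0)$ with $c_1>0$, while $|I|\ls D$.
For $s=0$ the last term is absorbed at the cost of $O(R^{\nu-2})$. For other $s$ we use the result for
$s=0$. Thus
\begin{equation}\label{vir}
 \int_{t'}^{t''}R^\nu\Omega_s^2\,dt\ls\Big(1+\ln\frac{T(t'')}{T(t')}\Big)\sup_{[t',t'']}\big(D+T^{\nu-1}\big).
\end{equation}

\subsection{Accuracy of the conservation law}

By (\ref{N}), $|\dot N|\ls R^{\nu-1}\Omega_0+R^{\nu-2}$. Let $B_k$ be the maximum of $|N-N_0|$ over the
times under consideration with $T\le2^kR_0$, and let $\beta_k=(2^kR_0)^{\nu-1}$. The Cauchy-Schwarz
inequality, (\ref{D}) and (\ref{vir}) give
\[
 B_k\le B_{k-1}+C\sqrt{\beta_k(B_k+\beta_k)},
\]
and so $\sqrt{B_k}\le\sqrt{B_{k-1}}+C'\sqrt{\beta_k}$. Summation yields
\begin{equation}\label{crude}
 D+|N-N_0|\ls(1+\Phi)^2\quad(\nu=1),\qquad D+|N-N_0|\ls T\quad(\nu=2).
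\end{equation}
This closes the continuity argument for $t\le cR_0^2$ in space and for $\Phi\le c\sqrt{R_0}$ in the plane.

For $t\le KR_0$, estimates (\ref{vir}) and (\ref{crude}) give $\int W_0\,dt\le C_K$. In the variables
$(R,R_0V)$, Eqs.~(\ref{V}) and (\ref{R}) are then the Newton equation (\ref{law}), whose Lipschitz
constant is $O(1/R_0)$, with errors of bounded integral. Gronwall's inequality proves part (ii).

\section{Evolution of shallow solitons}

In this section $T\ge T_1=R_0^{3/\nu}$, and time integrals start at $T=T_1$. Since
$\ka\asymp(R_0/T)^{\nu/3}$, we now have $\ka\ls1/L$. Let $\chi=X(y/L)$, where $X(s)=0$ for $s\le-2$,
$X(s)=1$ for $s\ge-1$, and $X'$ is the eighth power of a smooth function. Thus $\chi_r$ is supported in
a layer just inside the soliton.

\subsection{Sound arriving from the interior}

Waves emitted inwards are focused at the center and later overtake the soliton. We bound their total
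flux without any information about the focusing itself.

For $r\ge R/2$ the energy bound gives $|\eta|\ls(E/R^\nu)^{1/2}\asymp\ka^{3/2}\ll1$. We can therefore use the
density $\rho=1+\eta$ and the velocity $u=j/\rho$. We shall prove that
\begin{equation}\label{flux}
 \int\mathcal F\,dt\ls\Phi_1+\frac{\Phi}{L^2},\qquad
 \mathcal F=\int\chi_r\big[(\eta-Vu)^2+\ka^2u^2+\eta_r^2\big]r^\nu dr .
\end{equation}

First we estimate the mass $M=\int_0^r\eta\,r'^\nu dr'$. In Cartesian coordinates the conservation laws
of mass and momentum give
\[
 \eta_{tt}-\Delta\eta+\tfrac14\Delta^2\eta=
 \prt_k\prt_l\big[\mathrm{Re}(\prt_k\bar\psi\,\prt_l\psi)+\tfrac12\delta_{kl}\eta^2\big].
\]
The $L^1$ norms of the bracket, and of the initial values of $\eta$ and $j$, are $O(E)$. Duhamel's formula
gives $|\hat\eta(k,t)|\ls E(1+t|k|)$. The Fourier transform of the indicator of a ball of radius $r$ is
$O(r^{\nu/2}|k|^{-1-\nu/2})$. Using the pointwise bound on $\hat\eta$ for $|k|<k_0$ and $\|\eta\|_2^2\ls E$
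for $|k|>k_0$, where $k_0T\gtrsim1$, we get
\[
 |M|\ls r^{\nu/2}\big(ETk_0^{1+\nu/2}+E^{1/2}k_0^{-1/2}\big).
\]
The choice $k_0=(T\sqrt E)^{-2/(\nu+3)}$ yields $M^2\ls\mu r^\nu$ with $\mu=E(T\sqrt E)^{2/(\nu+3)}$.
For both values of $\nu$,
\begin{equation}\label{omega}
 \omega\equiv E\ka^{3/2}+\mu/T\ls\Phi_1(T_1/T)^{1/2}.
\end{equation}

Next consider $\mathcal P=\int\chi\eta u\,r^\nu dr$. The hydrodynamic form of Eq.~(\ref{gp}) implies
\begin{gather*}
 (\eta u)_t+\Sigma_r=-\frac\nu r\rho u^2+\eta\Big(\frac{\nu\eta_r}{4r\rho}\Big)_r,\\
 \Sigma=\tfrac12(\eta^2+u^2)+\eta u^2+\frac{(3+2\eta)\eta_r^2}{8\rho^2}-\Big(\frac{\eta\eta_r}{4\rho}\Big)_r,
\end{gather*}
and hence
\[
 \dot{\mathcal P}=\int(\chi_r\Sigma+\chi_t\eta u)r^\nu dr+\nu\int\chi(\Sigma-\rho u^2)r^{\nu-1}dr
 -\int(\chi r^\nu\eta)_r\frac{\nu\eta_r}{4r\rho}\,dr .
\]
The last two integrals equal $\frac\nu2\mathcal B+O\big(\omega/T+\mathcal F/(\ka R)\big)$, where
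\[
 \mathcal B=\int\chi\big(\eta^2+\tfrac14\eta_r^2-j^2\big)r^{\nu-1}dr .
\]
In the first integral $\chi_t=-(V+O(\delta^{1/2}\ka^2))\chi_r$, and by (\ref{point}) the energy
$\int h\,dr$ of the layer is $O(\delta\ka^3)$. We estimate the term $\eta u^2$ as in (\ref{cubic}), with the
supremum taken on $\chi_r^{1/2}\eta$, and integrate the last term of $\Sigma$ by parts. Apart from a small
multiple of $\mathcal F$, both steps leave only $O(\int\chi_{rr}^2\chi_r^{-1}\eta^2r^\nu dr)$.
Since $X''^2\ls X'^{7/4}$, Young's inequality gives
\[
 \chi_{rr}^2/\chi_r\ls\ka^2\chi_r/L+\ka^3/L^6 .
\]
As $E\ka^3/L^6\asymp T^{\nu-2}/L^2$, we obtain, with some $c_2>0$,
\begin{equation}\label{Pdot}
 \dot{\mathcal P}\ge c_2\mathcal F+\tfrac\nu2\mathcal B-C\big(\omega/T+T^{\nu-2}/L^2\big).
\end{equation}

The term $\mathcal B$ has no definite sign. To cancel it, put $m=M/r^{\nu+1}$ and
$\mathcal C=\int\chi jm\,r^\nu dr$. We have $m_t=-j/r$, $m_r=(\eta-(\nu+1)m)/r$ and
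\[
 j_t=-\big(\eta+\tfrac12\eta^2+|\psi_r|^2-\tfrac14\Delta\eta\big)_r-\frac\nu r|\psi_r|^2 .
\]
With $F=\chi_rm+\chi(\eta-m)/r$ this gives
\[
 \dot{\mathcal C}=\int\Big[\chi_tjm+F\big(\eta+\tfrac12\eta^2+|\psi_r|^2\big)+\tfrac14F_r\eta_r
 -\frac\chi r\big(j^2+\nu m|\psi_r|^2\big)\Big]r^\nu dr .
\]
On the support of $\chi$ we have $r^\nu m^2\ls\mu/r^2$ and, by the Cauchy-Schwarz inequality,
$|m|\ls\ka^2(\ka R)^{-1/2}$. Besides $\mathcal B$, the last integral contains three kinds of terms.
\begin{itemize}
\item The term $\int\chi m\eta\,r^{\nu-1}dr=-\frac12\int(\chi r^{-\nu-2})_rM^2dr$ is $O(\mu/T^2)$.
\item The other terms without derivatives of $\chi$ are cubic or carry the factor $r^{-2}$. They are
$O(\omega/T)$.
\item The integrands in the layer are bounded by $r^\nu$ times
\[
 \chi_r|m|\big(|\eta-Vu|+\ka^2|u|+h\big)+|\chi_{rr}m\eta_r|+\chi_r|\eta_r|(|\eta|+|m|)/r .
\]
They contribute at most $\frac12c_2\mathcal F+O(\mu/T^2)$.
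\end{itemize}
Therefore $\mathcal G=E-\mathcal P+\frac\nu2\mathcal C$ satisfies
\begin{equation}\label{Gdot}
 \dot{\mathcal G}\le-\tfrac12c_2\mathcal F+C\big(\omega/T+T^{\nu-2}/L^2\big).
\end{equation}

Integration by parts shows that $\int\chi m\eta\,r^\nu dr=O(\mu/T)$. Hence
\[
 \mathcal G=\int(1-\chi)h\,r^\nu dr+\int\chi\big[\tfrac12(\eta-j-\tfrac\nu2m)^2+\tfrac18\eta_r^2\big]r^\nu dr+O(\omega),
\]
so that $\mathcal G\ge-C\Phi_1$ at all times. By (\ref{point}) and $\eta_r=2aa_r-bv_r$,
\[
 |\eta-j|+|\eta_r|\ls\ka^3\sech^2y+|U|+W .
\]
At $T=T_1$ we thus have $\mathcal G\ls D+Ne^{-L}+\ka^2N+\omega\ls\Phi_1$, by (\ref{crude}), (\ref{omega}) and
$N\asymp L^2T^{\nu-1}$. Integration of (\ref{Gdot}) proves (\ref{flux}).

\subsection{Reaction of the emitted sound}

Let $w=\xi+v$ and $z=\xi-v$ be the outgoing and the incoming wave. Put
\[
 \Omega^2=\Omega_0^2+\int_{-2}^0\Omega_s^2\,ds,\qquad
 \mathcal R=\frac{R^{\nu-1}\Omega+R^{\nu-2}}L+\frac{R^\nu\Omega^2}{L^2}.
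\]
Since $z=\xi-Vv+O(\ka^2|v|)$, we have $\ka\int e^{-|y|}|z|\,dr\ls\Omega$. Also
$\frac12v-\xi=-\frac14w-\frac34z$. With (\ref{shape}) and $\ka\ls1/L$, Eq.~(\ref{N}) becomes
\begin{equation}\label{N2}
 \dot N=-\tfrac\nu4R^{\nu-1}\ka\int n_0w\,dr+O(\mathcal R).
\end{equation}

To find the last integral we add Eqs.~(\ref{kb2}):
\begin{multline}\label{w}
 w_t+\big(w-\tfrac18w_{rr}+\tfrac18z_{rr}+\xi v+\tfrac12v^2-\tfrac12\sigma v_r\big)_r\\
 =\frac{\nu(2V-1)}{3R}\ka^2\sech^2y+O(\mathcal E/R).
\end{multline}
Let $g$ be the convolution of $e^{-2|y|}$ with $\sech^2y$. It is even, satisfies $g-\frac14g''=\sech^2y$
and $\int g\,dy=2$, and $(1+|y|)g+|g''|\ls e^{-|y|}$. Define
\[
 G=2(1-\chi)-\int_y^\infty g\,dy',\qquad J=\frac{R^{\nu-1}}{\ka}\int Gw\,dr .
\]
The function $G$ is bounded on $-2L\le y\le0$ and decays exponentially outside this interval. We cut it
off near $r_1$ as we did with $\zeta$. It follows that
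\begin{equation}\label{Gb}
\begin{gathered}
 J^2\ls DT^{\nu-1}/L,\qquad \int|G_r||U|^2dr\ls\Omega^2/\ka^2,\\
 \int(|G|+|yG_y|)(|U|+W)\,dr\ls L\Omega/\ka^2 .
\end{gathered}
\end{equation}

We differentiate $J$ by means of (\ref{w}), using
$1-\dot R=\frac12\ka^2+O(\ka^2/L^2+W_0)$. The main linear term is
\[
 \tfrac12R^{\nu-1}\ka^2\int\big(G_y-\tfrac14G_{yyy}\big)w\,dr
 =R^{\nu-1}\ka\int(n_0-\chi_r)w\,dr+O(\mathcal R).
\]
Since $g$ is even, $\int G\sech^2y\,dy=-2+O(e^{-L})$, so the explicit source contributes
$-\frac23\nu R^{\nu-2}+O(\mathcal R)$. The remaining terms are $O(\mathcal R)$ by (\ref{Gb}):
\begin{itemize}
\item The quadratic terms, and the term $W_0$ in $\dot R$, give
$R^{\nu-1}\Omega^2/\ka^3\asymp R^\nu\Omega^2/L^2$.
\item The terms with $\mathcal E$, $\sigma$, $\dot\ka$, $\dot L$ and the derivative of $R^{\nu-1}$ give
$R^{\nu-2}(L\Omega/\ka^3+L^{-2})$.
\item The term with $z$ and the rest of $\dot R$ give $R^{\nu-1}(\ka+L^{-2})\Omega$.
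\end{itemize}

Finally, Eq.~(\ref{cur}) shows that $w=\eta+j-\xi v+((1+V+\frac12v)a)_r$. In the layer
$|a+\ka|\ls W/\ka+\ka e^{-2L}$ and $|\chi_{rr}|\ls\ka^2/L^2$. After an integration by parts we may
therefore replace $\int\chi_rw\,dr$ by $\int\chi_r(\eta+j)dr$, at the cost of $O(\mathcal R)$ in $\dot J$.
Combination with (\ref{N2}) gives
\begin{equation}\label{key}
 \frac d{dt}\Big(N+\frac\nu4J\Big)=-\frac{\nu^2}6R^{\nu-2}
 +O\Big(\mathcal R+\sqrt{R^{\nu-2}\mathcal F}\Big).
\end{equation}

\subsection{Law of the energy loss}

Put $B=\Phi_1+\Phi+\max_{[0,t]}|N-N_0|$. Then $D+T^{\nu-1}\ls B\ls N_0$ and $L^{-2}\ls\Phi/N_0$.
Estimate (\ref{vir}) gives $L^{-2}\int R^\nu\Omega^2dt\ls\Phi B/N_0$ in both dimensions. Since $L$ does not
increase with time,
\[
 \int\mathcal R\,dt\ls\Phi\sqrt{B/N_0}.
\]
Also $\int R^{\nu-2}dt=\Phi+O(\Phi_1)$; for $\nu=1$ this follows from $\dot R=1+O(\ka^2)$ and $R\asymp T$.
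We integrate (\ref{key}) and use (\ref{flux}), (\ref{Gb}), and (\ref{crude}) at $T=T_1$:
\begin{equation}\label{fin}
 \Big|N-N_0+\frac{\nu^2}6\Phi\Big|\ls\Phi_1+\sqrt{\Phi_1\Phi}+\Phi\sqrt{B/N_0}+\sqrt{B\Phi/L}.
\end{equation}
The right-hand side increases with $t$. Taking the maximum over time we find
$B\ls\Phi_1+\Phi+\sqrt{B\Phi}$, that is, $B\ls\Phi_1+\Phi$.

Together with (\ref{D}) and (\ref{crude}) this gives $D+|N-N_0|\ls\Lambda$, with a constant independent
of $\delta$. For small $c$ the second condition in (\ref{H}) is therefore strict as long as
$\Phi\le cR_0^\nu$. The other two conditions were improved above, so the continuity argument is
complete. Part (i) follows from (\ref{small}), (\ref{point}) and (\ref{R}). Substitution of $B\ls\Phi$ into
(\ref{fin}) gives (\ref{main}).

For the last assertion we apply (\ref{en2}) on $|y|\le L$:
\[
 \Big|\int_{|y|\le L}h\,r^\nu dr-\tfrac43N\Big|\ls
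 \frac{R^\nu}{\ka}\Big(L\int_{-1}^1W_s^2\,ds+W_1^2+W_{-1}^2\Big)+\frac\Lambda L .
\]
By (\ref{vir}) the mean value of the first term over $[t/2,t]$ is $O(L\Lambda/(t\ka^3))=O(\Lambda/L)$.
This proves the theorem.

The coefficient $\nu^2/6$ can be checked against the usual heuristic picture of a shelf
(cf.~\cite{kk79,j99}). An outgoing wave conserves $\int\eta\,r^{\nu/2}dr$, and the soliton contributes
$-2\ka R^{\nu/2}$ to this integral. The change of this contribution is balanced by a shelf which
lengthens at the rate $1-V\approx\ka^2/2$ and so has the height $2\nu/(3\ka R)$. The shelf takes away the
energy $\frac29\nu^2R^{\nu-2}$ per unit time, which agrees with the value of $-\frac43\dot N$ in (\ref{key}).

\section{Conclusion}

We have proved that the quasiparticle law of Ref.~\cite{kk10} describes radial solutions of the GP
equation through the black turning point and far into the shallow regime. At late times it must be
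replaced by
\[
 R(1-V^2)^{3/2}\simeq N_0-\tfrac16\ln\frac R{R_0}\quad\text{(ring)},\qquad
 R^2(1-V^2)^{3/2}\simeq N_0-\tfrac23t\quad\text{(sphere)},
\]
with the accuracy stated in (\ref{main}). The coefficients do not depend on the initial radius or depth.

The proof follows the soliton until it has lost a small fixed fraction of its energy. Extrapolation
suggests that a ring disappears at $\ln(R/R_0)\approx6N_0$, but this is not proved here. The
transformation (\ref{miura}) relies on the Kerr nonlinearity, and we have not treated the saturable media
and traps also considered in Ref.~\cite{kk10}. Exact radial symmetry is essential, since other
perturbations grow through the snake instability \cite{kt88}.

\end{document}
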